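\documentclass[10pt,twoside,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remarque}[theo]{Remark}
\newtheorem{exemple}[theo]{Example}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\e{\varepsilon}
\def\p{\partial}
\def\PP{\mathcal P}
\def\LL{\mathcal L}
\def\CC{\mathcal C}
\def\FF{\mathbf F}
\def\RF{\mathrm{RF}}
\def\g{\mathfrak g}
\def\wt{\widetilde}
\def\wh{\widehat}

\begin{document}

\title{Colored cycles, reduced groups and surface-links up to link-homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify oriented surfaces in the $4$--ball up to link-homotopy, for any number of components, any genus and any boundary link, with or without self-intersections. The complete invariant consists of the reduced peripheral system and a class in the fourth homotopy group of a space built from this system. This removes both hypotheses from the classification of knotted punctured spheres by Audoux, Meilhan and Yasuhara. We deduce that Milnor invariants still classify in a wider range, but that some closed $5$--component surface-link with vanishing non repeated Milnor invariants is not link-homotopically trivial. We also obtain a short proof of the Schneiderman--Teichner theorem on link maps of two spheres, and we prove a conjecture of Bartels and Teichner.
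\end{abstract}

\maketitle

\section*{Introduction}

A \emph{link map} is a map under which distinct components have disjoint images, and a \emph{link-homotopy} is a deformation through such maps. Milnor introduced this relation for classical links, and showed that a link is link-homotopically trivial exactly when its non repeated invariants vanish \cite{Milnor}. In dimension four, the first non trivial link map of two spheres is due to Fenn and Rolfsen \cite{FR}. Bartels and Teichner then proved that embedded spheres can always be pulled apart \cite{BT}, and Schneiderman and Teichner \cite{ST} classified link maps of two spheres by Kirk's invariants \cite{Kirk}.

For surfaces with boundary, classifications were obtained for $2$--string links \cite{AMW} and for concordances of slice links \cite{MY}. The most general result is that of Audoux, Meilhan and Yasuhara \cite{AMY}: embedded surfaces \emph{of genus zero} bounded by a \emph{slice} link are classified by the non repeated Milnor invariants of \cite{cutAMY}. The two hypotheses serve to reduce the problem to ribbon surfaces, by way of \cite{BT}. Many invariants are available outside of this range \cite{cutAMY,kirkAMY,Jab,Mar,Stirling}, but to our knowledge they were known to be complete only on special families, such as spun $3$--component links \cite{cutAMY}. Our main result treats the general case.

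\begin{theo*}[Theorem \ref{thm:main}]
Let $f_0$ be a link map of a compact oriented surface in $B^4$, with reduced peripheral system $\PP$. There is an explicit $2$--connected space $K$, built from $\PP$, and a subgroup $\mathcal A(\PP)$ of $\pi_4(K)$ with the following property. Link maps $f$ with the same boundary as $f_0$, whose reduced peripheral system is identified with $\PP$, are classified up to link-homotopy by an invariant $\theta(f_0,f)\in\mathcal A(\PP)$, and every value occurs.
\end{theo*}

\noindent The subgroup $\mathcal A(\PP)$ is all of $\pi_4(K)$ when no component is closed. In these terms, the theorem of \cite{AMY} says that $\theta$ vanishes on knotted punctured spheres. We extend this as follows.

\begin{theo*}[Theorems \ref{thm:milnor} and \ref{thm:two}]
Surface-links of any genus, bounded by a link $L$ and without closed component, are classified up to link-homotopy by their non repeated Milnor arc-invariants in each of the following cases:
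\begin{itemize}
\item all Milnor invariants of $L$ and all Milnor loop-invariants of the surfaces vanish;
\item there are two components, $L$ is arbitrary, and the non repeated loop-invariants vanish.
\end{itemize}
\end{theo*}

\noindent In the first case, the condition on loops is automatic in genus zero, while the condition on $L$ cannot be dropped (Example \ref{ex:hopf}). The proof of the second case also recovers the theorem of \cite{ST}.

One may hope that the second case holds for any number of components, which would be the $4$--dimensional analogue of Milnor's theorem. It does not.

\begin{theo*}[Theorem \ref{thm:five}]
For every $\ell\geq5$, there is a closed $\ell$--component surface-link with vanishing non repeated Milnor invariants which is not link-homotopically trivial. There is also a non trivial link map of $\ell$ spheres whose higher order Kirk invariants all vanish.
\end{theo*}

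\noindent We do not compute $\pi_4(K)$ in general, and we leave open whether such examples exist for $\ell=3$ or $4$. Our last application was conjectured in \cite[Sec.~1]{BT}, and was known for two components \cite{ST}.

\begin{theo*}[Theorem \ref{thm:BT}]
A link map of $2$--spheres in $4$--space with at most one non embedded component is link-homotopically trivial.
\end{theo*}

Several ideas are borrowed. The invariant $\theta$ is modeled on the homotopy invariants of Orr \cite{Orr} and Cochran \cite{Cochran}. Realizing the reduced group by Casson's finger moves, and using the homology of free nilpotent groups to prove triviality, both come from \cite{BT}. Our geometric step, Theorem \ref{thm:cob}, is a relative of ``link concordance implies link-homotopy'' \cite{BT,BPT} in which the topology of the surface is allowed to change. We prove it directly.

Section \ref{sec:cycles} introduces colored cycles and states Theorem \ref{thm:cob}. Section \ref{sec:classif} constructs the space $K$ and proves the classification, and Section \ref{sec:appli} contains the applications. Theorem \ref{thm:cob} is proved in Section \ref{sec:proof}, and a homology computation is carried out in Section \ref{sec:algebra}.

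\subsection*{Notation}
Manifolds are smooth, compact and oriented. We fix a surface $\Sigma$ with components $\Sigma_1,\ldots,\Sigma_\ell$ and a possibly empty link $L\colon\p\Sigma\to S^3$. Link maps are proper maps $\Sigma\to B^4$ extending $L$, and \emph{surface-links} are embedded link maps. They are parametrized; to compare images, as in \cite{AMY}, one allows precomposition with diffeomorphisms of $\Sigma$ fixing the boundary. Maps of codimension two are taken to be generic, so that their images are polyhedra, and we often denote a manifold and its image by the same letter. A \emph{$G$--cover} is a principal bundle with discrete group $G$, acting on the left. The lower central series of $G$ is $(\gamma_kG)_k$.

\section{Colored cycles}\label{sec:cycles}

\subsection{Reduced peripheral systems}\label{sec:periph}

Let $f$ be a link map, with meridians $m_1,\ldots,m_\ell$. Its \emph{reduced group} $G$ is the largest quotient of $\pi_1(B^4\setminus f(\Sigma))$ in which the normal closure $N_i$ of each $m_i$ is abelian. It is a finitely presented nilpotent group of class at most $\ell$, generated by the $m_i$; see \cite{Milnor} or \cite[Sec.~2]{BT}. The quotient $Q_i=G/N_i$ acts on $N_i$ by conjugation.

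Let $\xi$ be the regular $G$--cover of the complement. The $Q_i$--cover $\xi/N_i$ extends uniquely across the $i$--th component, and pulls back to a $Q_i$--cover $\wt\Sigma_i$ of $\Sigma_i$. Given $x\in\wt\Sigma_i$ above a non singular point, lift a small meridian to $\xi$, starting at a point $y$ above the sheet of $x$. The lift ends at $\mu_i(x)\,y$ for some $\mu_i(x)\in N_i$, which does not depend on $y$ since $N_i$ is abelian. This defines a locally constant equivariant map $\mu_i\colon\wt\Sigma_i\to N_i$, whose image generates $N_i$.

\begin{defi}
The \emph{reduced peripheral system} $\PP(f)$ consists of the group $G$, the subgroups $N_i$, the covers $\wt\Sigma_i$, the maps $\mu_i$, the restriction $\xi_L$ of $\xi$ to $S^3\setminus L$, and the identifications of $\wt\Sigma_i$ with $\xi_L/N_i$ over $\p\Sigma_i$. An \emph{isomorphism} of such systems is an isomorphism of groups, together with equivariant isomorphisms of covers over the identity, respecting all these data.
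\end{defi}

\begin{remarque}\label{rk:longitudes}
This is a basepoint-free form of the usual data of meridians and longitudes \cite{AMY,cutAMY}. Suppose that no component is closed, and fix paths from a basepoint in $S^3$ to the components of $L$. They give a preferred meridian $m_i$ at the first boundary circle of $\Sigma_i$. They also assign a \emph{longitude} in $Q_i$ to each loop based on that circle, and to each arc joining it to another boundary circle. Since $G$ is nilpotent, $\xi_L$ is determined by the monodromy of one meridian for each component of $L$, and these are the conjugates of the $m_i$ by the arc-longitudes. Hence $\PP(f)\cong\PP(f')$ if and only if $m_i\mapsto m_i'$ extends to an isomorphism of reduced groups which matches the longitudes.
\end{remarque}

\subsection{Definition of colored cycles}

From now on we fix a link map $f_0$, and the above notation refers to $\PP=\PP(f_0)$. For each $i$, we also fix a connected complex $Y_i$ of dimension at most two, a $\pi_1$--surjective map $q_i\colon\Sigma_i\to Y_i$, and a $Q_i$--cover $\wt Y_i$ with an identification $q_i^*\wt Y_i=\wt\Sigma_i$. The map $\mu_i$ then descends to $\wt Y_i$. One can always take $Y_i=\Sigma_i$, but smaller complexes are convenient in computations.

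For a space $U$ with a $Q_i$--cover $\wt U$, we set
\[ \wh U=(\wt U\times\wt Y_i)/Q_i. \]
This is a bundle over $Y_i$ with fiber $\wt U$. A map to $\wh U$ amounts to a map to $U$, a map to $Y_i$, and an isomorphism between the two induced covers.

\begin{defi}
A \emph{colored cycle} $M$ in a $d$--manifold $V$ consists of:
\begin{itemize}
\item generic proper maps to $V$ of $(d-2)$--manifolds $M_1,\ldots,M_\ell$, possibly empty or disconnected, with disjoint images; we call $M_i$ the \emph{$i$--th color};
\item a $G$--cover $\xi$ of their complement such that $\xi/N_i$ extends to $V_i=V\setminus\bigcup_{j\neq i}M_j$;
\item lifts $M_i\to\wh V_i$ satisfying the \emph{meridian condition}: the monodromy of $\xi$ around $M_i$, computed as in Section \ref{sec:periph}, is given by $\mu_i\colon\wt Y_i\to N_i$.
\end{itemize}
A \emph{cobordism} is a colored cycle in $V\times[0,1]$ which is a product on $\p V\times[0,1]$.
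\end{defi}

The link map $f_0$ is a colored cycle in $B^4$, and its boundary makes $L$ a colored cycle in $S^3$. A cycle is \emph{bounded by $L$} if its boundary is identified with this one. A \emph{colored link map} is a cycle bounded by $L$ whose $i$--th color is $\Sigma_i$, mapped to $Y_i$ by $q_i$, for all $i$. A \emph{colored link-homotopy} is a cobordism which is the track of a link-homotopy, the maps $q_i$ being constant in time.

\subsection{Extending colorings}

Let $P_i$ be the cellular chain complex of $\wt Y_i$, and let $\e\colon P_i\to N_i$ be the equivariant chain map given by $\mu_i$ in degree zero. Let $U$ be a $d$--manifold with a $Q_i$--cover and a decomposition $\p U=\p_0U\cup\p_1U$. When $U$ is a codimension zero submanifold of $V$, we take $\p_0U=U\cap\p V$. Poincar\'e duality with coefficients in the complex $P_i$ gives
\[ H_{d-2}(\wh U,\p_0\wh U)=H_{d-2}(U,\p_0U;P_i)\cong H^2(U,\p_1U;P_i). \]
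We denote by $[M]^*$ the class dual to a map $(M,\p M)\to(\wh U,\p_0\wh U)$ of a $(d-2)$--manifold.

If the $Q_i$--cover is lifted to a $G$--cover over a subcomplex $A\subset U$, the obstruction to extending this lift is a class $o(U,A)\in H^2(U,A;N_i)$; on a disk, it is the monodromy of the boundary. When it vanishes, the extensions form a torsor under $H^1(U,A;N_i)$. Note that if $U$ is a regular neighborhood of a polyhedron of codimension two, then
\begin{equation}\label{eq:H1}
H^1(U,\p_1U;N_i)\cong H_{d-1}(U,\p_0U;N_i)=0.
\end{equation}

\begin{lemme}\label{lem:ext}
Suppose that a lift is given over $\p_1U$, and that $\e[M]^*=o(U,\p_1U)$. Then the lift extends to $U\setminus M$ so as to satisfy the meridian condition. This extension is unique if $H^1(U,\p_1U;N_i)=0$.
\end{lemme}

\begin{proof}
Let $X\subset U$ be the exterior of $M$. By duality, $H^2(U,X;N_i)$ is a group of top-dimensional cycles in the image of $M$, so its elements are determined by their values on meridian disks. The meridian condition therefore reads $o(U,X)=\e[M]^*$ in this group. Consider the exact sequence, with coefficients in $N_i$,
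\[ H^1(U,\p_1U)\to H^1(X,\p_1U)\xrightarrow{\delta}H^2(U,X)\to H^2(U,\p_1U)\to H^2(X,\p_1U). \]
By hypothesis $o(U,\p_1U)$ comes from $H^2(U,X)$, so $o(X,\p_1U)=0$ and the lift extends to $X$. The difference $o(U,X)-\e[M]^*$ is then in the image of $\delta$. Twisting the extension by $a\in H^1(X,\p_1U)$ changes $o(U,X)$ by $\pm\delta a$, and both claims follow.
\end{proof}

\begin{cor}\label{cor:ext}
Let $F$ be a colored cycle in a $4$--manifold, and let $U$ be a compact neighborhood of $F_i$ missing the other colors. Every bordism of $F_i$ in $\wh U$, relative to the boundary, yields a cobordism starting at $F$ which is a product outside $U$.
\end{cor}

\begin{proof}
Map the bordism properly to $U\times[0,1]$. Apply Lemma \ref{lem:ext} there, with $\p_1=(X\times\{0\})\cup(\p_1U\times[0,1])$, where $X\subset U$ is the exterior of $F_i$. The hypothesis can be checked on the deformation retract $(U,X)\times\{0\}$, where it is the meridian condition for $F$.
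\end{proof}

In particular, colorings can be carried along link-homotopies, since these can be subdivided so as to move one component at a time.

\subsection{Relation to link maps}

For $J\subset\{1,\ldots,\ell\}$, let $G_J$ be the quotient of $G$ by all $N_i$ with $i\notin J$. Two commuting elements $a,b$ of a group define a torus class $a\wedge b$ in its second homology.

\begin{lemme}\label{lem:group}\leavevmode
\begin{enumerate}
\item The group $H_2(G_J)$ is generated by the tori $\mu_j(x)\wedge g$, where $j\in J$, $x\in\wt Y_j$, and $g\in G$ preserves the component of $x$.
\item Let $F$ be a colored cycle in $B^4$ such that, for $j\in J$, the surface $F_j$ is connected and $\pi_1(F_j)\to\pi_1(Y_j)$ is onto. Then the monodromy identifies the reduced group of $B^4\setminus\bigcup_{j\in J}F_j$ with $G_J$.
\end{enumerate}
\end{lemme}

\begin{proof}
(1) Let $Z$ be the complement of the components of $f_0$ indexed by $J$, and write $G_J=\pi/R$ with $\pi=\pi_1(Z)$. There is an exact sequence $H_2(Z)\to H_2(G_J)\to R/[\pi,R]$. By Alexander duality, $H_2(Z)$ is generated by the Clifford tori of the double points and by products of a meridian with a loop on the surface. The last group is generated by commutators of two meridians of a same component, which are images of tori. All these tori have the required form.

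(2) Let $G'$ be this reduced group. The monodromy induces a map $G'\to G_J$ since the $N_j$ are abelian. It is an isomorphism on $H_1$, hence onto by nilpotency. Given a torus $\mu_j(x)\wedge g$ as in (1), lift $\mu_j(x)$ to a meridian $m\in G'$. The element $m$ commutes with its normal closure and with the push-offs of loops on $F_j$. By hypothesis, some product of such elements maps to $g$. So $H_2(G')\to H_2(G_J)$ is onto. Both groups being nilpotent, Stallings' theorem \cite{Stallings} shows that $G'\to G_J$ is an isomorphism.
\end{proof}

An isomorphism $\PP(f)\cong\PP$ makes $f$ a colored link map. By Lemma \ref{lem:group}, every colored link map arises in this way.

Call a cycle $F$ bounded by $L$ \emph{admissible} if each map $F_i\to Y_i$ is homologous to $q_i$ relative to the boundary.

\begin{theo}\label{thm:cob}
Every admissible colored cycle is cobordant to a colored link map, which is unique up to colored link-homotopy.
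\end{theo}

The proof uses only the present section, and is given in Section \ref{sec:proof}.

\section{Classification up to link-homotopy}\label{sec:classif}

\subsection{The classifying space}

Let $C$ be a non negatively graded complex of $Q_i$--modules. Shifted up by two, it corresponds to a simplicial abelian group with an action of $Q_i$. Let $\LL(C)\to BQ_i$ be the associated bundle; when $C$ is a module, its fiber is $K(C,2)$. This bundle represents twisted cohomology: given a map $U\to BQ_i$, the space of sections over $U$ which vanish on $A$ has $k$--th homotopy group $H^{2-k}(U,A;C)$.

Choose a section $e_i$ of $\LL(N_i)$ representing the extension $N_i\to G\to Q_i$, and set
\[ E_i=\big\{(z,c)\ \big|\ z\in\LL(P_i),\ c\textrm{ a path from $\e(z)$ to $e_i$ in a fiber of $\LL(N_i)$}\big\}. \]
The projection $E_i\to\LL(P_i)$ is a fibration with fiber $K(N_i,1)$. The subspace $\{z=0\}$ is a $K(G,1)$, which we identify with $BG$. The coordinate $z$ defines a class $u_i\in H^2(E_i,BG;P_i)$, and the coordinate $c$ shows that $\e u_i=o(E_i,BG)$.

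\begin{defi}
The space $K$ is the union of the mapping cylinders of the maps $BG\to E_i$, for $i=1,\ldots,\ell$, glued along $BG$.
\end{defi}

We regard each cylinder as a part of $E_i$. Let $M$ be a colored cycle in $V$, and let $\nu_i$ be disjoint regular neighborhoods of its colors. A map $h\colon V\to K$ is \emph{adapted} to $M$ if it sends the exterior to $BG$ by a map classifying $\xi$, sends $\nu_i$ to $E_i$, and satisfies $h^*u_i=[M_i]^*$ in $H^2(\nu_i,\p_1\nu_i;P_i)$.

\begin{lemme}\label{lem:adapted}
Every colored cycle has an adapted map, unique up to homotopy.
\end{lemme}

\begin{proof}
The covers determine, up to homotopy, the map on the exterior and compatible maps $\nu_i\to BQ_i$. Consider the spaces of sections of $\LL(P_i)$ and of $\LL(N_i)$ over $(\nu_i,\p_1\nu_i)$. The space of lifts $\nu_i\to E_i$ relative to $\p_1\nu_i$ is the homotopy fiber of the map $\e$ between them, over a point of the component $o(\nu_i,\p_1\nu_i)$. It has a component above $[M_i]^*$ by the meridian condition, and only one by \eqref{eq:H1}.
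\end{proof}

\begin{lemme}\label{lem:conn}
The space $K$ is $2$--connected. In particular, $\pi_4(K)$ equals the stable group $\pi_4^s(K)$.
\end{lemme}

\begin{proof}
Since $\e$ is onto, $\pi_1(E_i)=Q_i$, and $K$ is simply connected by van Kampen's theorem. We have $\pi_2(E_i,BG)=H_0(P_i)$. By the Hurewicz theorem $H_2(E_i,BG)=\Z$, and a generator has boundary $[m_i]$. So $H_2(K,BG)\to H_1(G)$ is an isomorphism, and $H_2(G)\to H_2(K)$ is onto. Each torus of Lemma \ref{lem:group} is the boundary of a solid torus whose core is a colored cycle. An adapted map shows that it is null-homologous in $K$.
\end{proof}

For a colored cycle $M$ in $S^4$, let $\theta(M)\in\pi_4(K)$ be the class of an adapted map. It is additive under split union.

\begin{prop}\label{prop:PT}
Every element of $\pi_4(K)$ is of the form $\theta(M)$. Moreover, $\theta(M)=0$ if and only if $M$ bounds a colored cycle in $B^5$.
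\end{prop}

\begin{proof}
If $M$ bounds, then $\theta(M)=0$ by Lemma \ref{lem:adapted}. For the other two claims, let $V$ be $S^4$ or $B^5$, and let $h\colon V\to K$ be adapted on $\p V$ to a cycle $M'$. By transversality in the cylinders, we may assume that there are disjoint codimension zero submanifolds $U_i\subset V$ such that $h$ sends $U_i$ to $E_i$ and the closure of the rest to $BG$, and such that $\p_0U_i$ is the regular neighborhood of $M'_i$.

The class $h^*u_i$ is dual to an element of $H_{d-2}(\wh U_i,\p_0\wh U_i)$ with boundary $[M_i']$. Oriented bordism agrees with homology in degrees at most three, so this element is represented by a map $M_i\to\wh U_i$, generic in $U_i$, with $\p M_i=M'_i$. Let $X_i\subset U_i$ be its exterior. The section of $\LL(P_i)$ given by $h$ is then homotopic, relative to $\p_1U_i$, to a section which vanishes on $X_i$ and represents $[M_i]^*\in H^2(U_i,X_i;P_i)$.

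Lift this homotopy to $E_i$. The new map sends the exterior of $M=\bigcup M_i$ to $BG$, and the induced cover satisfies the meridian condition because $\e u_i=o(E_i,BG)$. Thus $h$ is homotopic to a map adapted to a colored cycle with boundary $M'$.
\end{proof}

\subsection{The classification}

By Proposition \ref{prop:PT}, sending $\theta(M)$ to the classes of the maps $M_i\to Y_i$ defines a homomorphism $\pi_4(K)\to\bigoplus_iH_2(Y_i)$.

\begin{defi}
We denote by $\mathcal A(\PP)$ the kernel of this homomorphism. For two colored cycles $F,F'$ bounded by $L$, we set $\theta(F,F')=\theta(F'\cup-F)$, the union being taken in $B^4\cup-B^4=S^4$.
\end{defi}

\begin{theo}\label{thm:main}
The map $f\mapsto\theta(f_0,f)$ is a bijection from the set of colored link maps, up to colored link-homotopy, onto $\mathcal A(\PP)$. In particular, a link map $f$ is link-homotopic to $f_0$ if and only if there is an isomorphism $\PP(f)\cong\PP(f_0)$ for which $\theta(f_0,f)=0$.
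\end{theo}

\begin{proof}
Let $F,F',F''$ be bounded by $L$, and let $D$ be a hexagon. Glue three copies of $B^4\times[0,1]$ to $S^3\times D$ along alternate sides of $D$. The result is $S^5$ with three balls removed. It contains the colored cycle made of $L\times D$ and of the products of $F$, $F'$ and $F''$ with $[0,1]$. An adapted map shows that
\begin{equation}\label{eq:add}
\theta(F,F')+\theta(F',F'')=\theta(F,F'').
\end{equation}
Viewing $B^5$ as $B^4\times[0,1]$, Proposition \ref{prop:PT} shows that $\theta(F,F')=0$ if and only if $F$ and $F'$ are cobordant. So $F\mapsto\theta(f_0,F)$ is well defined and injective on cobordism classes. It is onto $\pi_4(K)$, since the split union of $f_0$ with a closed cycle $M$ is sent to $\theta(M)$. By definition, $F$ is admissible if and only if $\theta(f_0,F)\in\mathcal A(\PP)$. The first claim now follows from Theorem \ref{thm:cob}, and the second one from Corollary \ref{cor:ext} and Lemma \ref{lem:group}.
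\end{proof}

\begin{exemple}\label{ex:hopf}
Suppose that $\ell=2$, and that each component carries a loop having linking number one with the other component. Then $G=\Z^2$, and we can take $Y_i=S^1$ with $\wt Y_i=\mathbb R$. The map $\e$ is a quasi-isomorphism, so $E_i\simeq S^1$ and $K\simeq S^1*S^1=S^3$. Hence there are exactly two colored link-homotopy classes, whatever the genus and the boundary.

For instance, let $f_0$ be the product concordance of a Hopf link in $B^3\times[0,1]$, and let $f_1$ be the trace of a full rotation of this link. Taking the basepoint on the axis, we see that $\PP(f_0)\cong\PP(f_1)$. The map $B^3/\p B^3\to S^3$ adapted to the Hopf link has degree $\pm1$, and $\theta(f_0,f_1)$ is its twisted spin, which generates $\pi_4(S^3)$. This class does not depend on colorings or parametrizations, since $E_i\simeq BQ_i$. So $f_0$ and $f_1$ are not link-homotopic, although they have genus zero and the same Milnor invariants. Their union is the twisted Hopf $2$--link of \cite{CKSS}.
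\end{exemple}

\section{Applications to Milnor and Kirk invariants}\label{sec:appli}

In this section, we assume that the non repeated Milnor loop-invariants of $f_0$ vanish. This means that all loop-longitudes are trivial in the groups $Q_i$. We can then take each $Y_i$ to be a point, so that $\wt Y_i=Q_i$ and $P_i=\Z Q_i$. Set $x_i=\mu_i(1)$. By Lemma \ref{lem:group}, applied to a trivial link of spheres, $G$ is the reduced quotient $\RF_\ell$ of the free group $\FF$ on $x_1,\ldots,x_\ell$. This group is torsion-free, by injectivity of the reduced Magnus expansion. It splits as $N_i\rtimes Q_i$, so we take $e_i=0$. The space $K$ and the group $\mathcal A(\PP)=\pi_4(K)$ now depend only on $\ell$.

\subsection{Surface-links with trivial loop-longitudes}

Call a surface-link \emph{$k$--trivial} if it has a push-off all of whose loops lie in $\gamma_k\pi$, where $\pi$ is the group of its complement. By the Chen--Milnor presentation of \cite{cutAMY}, any choice of meridians then gives an isomorphism $\FF/\gamma_k\FF\cong\pi/\gamma_k\pi$. The vanishing of all Milnor loop-invariants, repeated or not, means $k$--triviality for every $k$. The next proof follows \cite{Cochran} and \cite{BT}.

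\begin{lemme}\label{lem:ktriv}
There is an integer $k>\ell$ such that $\theta(S)=0$ for every closed $k$--trivial $\ell$--component surface-link $S$ in $S^4$, with any coloring.
\end{lemme}

\begin{proof}
The coloring trivializes the $Q_i$--cover over $S_i$. Since the monodromy $\pi\to G$ is onto, we can choose the path defining the meridian $m_i$ so that it carries the basepoint of $\xi$ to this trivialization. The monodromy of $m_i$ is then $x_i$.

Let $O_k$ be Orr's space, obtained from $B(\FF/\gamma_k\FF)$ by attaching a $2$--cell along each $x_i$. The push-off identifies $\nu_i$ with $S_i\times D^2$. The map from the exterior to $B(\FF/\gamma_k\FF)$ extends, through the projections $\nu_i\to D^2$, to a map $S^4\to O_k$. There is also a map $O_{\ell+1}\to K$, given by $\FF/\gamma_{\ell+1}\FF\to G$ and, on the $2$--cells, by maps adapted to their centers. The composite $S^4\to O_k\to O_{\ell+1}\to K$ is adapted to $S$.

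The space $O_k$ is simply connected, and $H_j(O_k)=H_j(\FF/\gamma_k\FF)$ for $j\geq2$. For any $r$ and any $j\geq2$, the map $H_j(\FF/\gamma_k\FF)\to H_j(\FF/\gamma_r\FF)$ is zero when $k$ is large; see \cite{BK} and \cite[Thm.~3]{BT}. By the Atiyah--Hirzebruch spectral sequence, $O_k\to O_{\ell+1}$ is therefore zero on $\pi_4^s$ for large $k$. We conclude with Lemma \ref{lem:conn}.
\end{proof}

\begin{theo}\label{thm:milnor}
Suppose that all Milnor invariants of $L$ vanish, and let $f_0,f_1$ be surface-links all of whose Milnor loop-invariants vanish. Then $f_0$ and $f_1$ are link-homotopic if and only if $\PP(f_0)\cong\PP(f_1)$. When no component is closed, this holds if and only if they have the same non repeated Milnor arc-invariants.
\end{theo}

\begin{proof}
Color $f_1$ using an isomorphism $\PP(f_1)\cong\PP(f_0)$, and let $k$ be as in Lemma \ref{lem:ktriv}. Igusa and Orr \cite{IO} proved that a link whose Milnor invariants of length at most $2k$ vanish bounds a $k$--trivial surface-link $T$ with one boundary circle on each component. The groups of $S^3\setminus L$ and $B^4\setminus T$ agree modulo $\gamma_k$, so $\xi_L$ extends to $B^4\setminus T$. Loops on $T$ have trivial monodromy, so the trivializations given along $L$ extend over $T$. Hence $T$ is a colored cycle bounded by $L$.

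For $j=0,1$, the push-offs of $f_j$ and $T$ both restrict to the zero framing of $L$. The fundamental group of each component of $f_j\cup-T$ is generated by conjugates of loops on $\Sigma$ and on $T$. So this closed surface-link is $k$--trivial, and $\theta(T,f_j)=0$. By \eqref{eq:add} we get $\theta(f_0,f_1)=0$, and Theorem \ref{thm:main} applies.

The last claim follows from Remark \ref{rk:longitudes}, since the non repeated arc-invariants are the coefficients of the reduced Magnus expansions of the arc-longitudes.
\end{proof}

In genus zero, the loop-longitudes are generated by conjugates of longitudes of $L$, so the hypothesis on loops follows from that on $L$. Theorem \ref{thm:milnor} thus contains the classification of \cite{AMY}.

\subsection{Two components}\label{sec:two}

We start with a computation valid for all $\ell$. Write $Q=Q_i$ and $N=N_i$. The reduced homology of $K(\Z Q,2)$ vanishes in odd degrees. It is $\Z Q$ in degree two, and in degree four it is the module $\Gamma(\Z Q)$ of symmetric tensors in $\Z Q\otimes\Z Q$. Both are free $\Z Q$--modules, as $Q$ is torsion-free. Hence the relative Serre spectral sequence of $E_i\to\LL(\Z Q)$, which converges to $H_*(E_i,BG)$, satisfies
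\begin{equation}\label{eq:ss}
\mathsf E^2_{2,q}=(\Z Q\otimes\Lambda^qN)_Q,\qquad
\mathsf E^2_{4,q}=(\Gamma(\Z Q)\otimes\Lambda^qN)_Q,\qquad
\mathsf E^2_{p,q}=0\ \textrm{ for }p=0,1,3,5.
\end{equation}
Multiplication by $2$ on $\Z Q$ and on $N$ induces a self-map $\psi_i$ of $(E_i,BG)$. On $G$, it squares $x_i$ and fixes the other generators. It acts on $\mathsf E^2_{2,q}$ by $2^{1+q}$, and on $\mathsf E^2_{4,q}$ by $2^{2+q}$.

Let $a\mapsto\overline a$ be the involution of $\Z Q$ which inverts group elements. The map $a\otimes b\mapsto\overline ab$ embeds $\Gamma(\Z Q)_Q$ in $\Z Q$, and we obtain a homomorphism
\[ \sigma_i\colon\pi_4(K)\to H_4(E_i,BG)\to\mathsf E^\infty_{4,0}\subset\Z Q_i. \]
It evaluates the cup square of $u_i$. So $\sigma_i(\theta(M))$ is the equivariant intersection number of $M_i$ with itself, and it vanishes when $M_i$ is embedded. For spheres, this is Kirk's invariant when $\ell=2$. For larger $\ell$, its vanishing implies that of the higher order Kirk invariants of \cite{Stirling,kirkAMY}.

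\begin{theo}\label{thm:two}
For $\ell=2$, the map $\sigma_1\oplus\sigma_2$ is injective. Consequently, the conclusion of Theorem \ref{thm:milnor} holds for $2$--component surface-links with vanishing non repeated loop-invariants, whatever the link $L$.
\end{theo}

\begin{proof}
Here $G$ is the Heisenberg group, so $H_2(G)=\Z^2$, $H_3(G)=\Z$ and $H_4(G)=0$. The group $Q_i$ is infinite cyclic, generated by $t$ say, and $I=\ker\e$ is the free module $(t-1)^2\Z[t^{\pm1}]$. The space $E_i$ fibers over the circle with fiber $K(I,2)$. Hence $H_2(E_i)=\Z$, $H_3(E_i)=0$, and $H_4(E_i)=\Gamma(I)_{Q_i}$ is torsion-free. The Mayer--Vietoris sequence
\[ 0\to H_3(K)\to\Z^2\to\Z\oplus\Z\to H_2(K)=0 \]
shows that $H_3(K)=0$. Therefore $\pi_4(K)=H_4(K)$, which injects into $\bigoplus_iH_4(E_i,BG)$.

Now $H_4(E_i,BG)$ is an extension of $H_3(G)$ by $H_4(E_i)$, and $\psi_i$ acts by $4$ on both. So this group is torsion-free and killed by $(\psi_i-4)^2$. The kernel of its map to $\mathsf E^\infty_{4,0}$ is $\mathsf E^\infty_{2,2}$, on which $\psi_i$ acts by $8$. This kernel is thus zero, which proves the injectivity. The consequence follows from Theorem \ref{thm:main}, since $f_1\cup-f_0$ is embedded.
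\end{proof}

\begin{remarque}
For two spheres, Theorems \ref{thm:main} and \ref{thm:two} show that Kirk's invariants classify link maps. This is the theorem of Schneiderman and Teichner \cite{ST}.
\end{remarque}

\subsection{Five components}

\begin{theo}\label{thm:five}
For $\ell\geq5$, there is a closed $\ell$--component surface-link with vanishing non repeated Milnor invariants which is not link-homotopic to a trivial one. There is also a link map of $\ell$ spheres which is not link-homotopically trivial, and on which all $\sigma_i$ vanish.
\end{theo}

\begin{proof}
Adding split components, we may assume that $\ell=5$. As recalled in Section \ref{sec:algebra}, $H_*(G;\Q)$ is multigraded, and $\psi_i$ acts by $2^{d_i}$ in multidegree $(d_1,\ldots,d_5)$. By Proposition \ref{prop:H4}, there is a class $c\in H_4(G)$ which is rationally non zero and homogeneous, with all $d_i\leq2$. The kernel of $H_4(G;\Q)\to H_4(K;\Q)$ is the sum of the images of the groups $H_5(E_i,BG;\Q)$. By \eqref{eq:ss}, the only possible eigenvalues of $\psi_i$ on the $i$--th group are $2^3$ and $2^4$. So this kernel lies in the multidegrees with some $d_i\geq3$, and $c$ is non zero in $H_4(K)$.

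We now realize $c$ by embedded surfaces. The group $N_i$ is free abelian of finite rank, and $x_i$ is primitive in it. So $BN_i=\mathbb T_i\times S^1$ for a torus $\mathbb T_i$, the circle representing $x_i$. Let $K'$ be obtained by gluing each $\mathbb T_i\times D^2$ to $BG$ along $BN_i\to BG$. The submanifold $\mathbb T_i\times\{0\}$ is a colored cycle in $\mathbb T_i\times D^2$, so adapted maps extend the identity of $BG$ to a map $K'\to K$. The proof of Lemma \ref{lem:conn} shows that $K'$ is $2$--connected. By the Hurewicz theorem, the image of $c$ in $H_4(K')$ is represented by a map $S^4\to K'$.

Make this map transverse to the $\mathbb T_i\times\{0\}$. The preimages form an embedded colored cycle, to which the composite $S^4\to K$ is adapted. Add a small sphere to each color. The monodromy is then onto $G$, so each $\wh V_i$ is connected, and by Corollary \ref{cor:ext} we can make each color connected by adding tubes. We obtain a colored surface-link $S$ with $\theta(S)\neq0$.

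By Lemma \ref{lem:group}, the reduced group of $S$ is $G$, and its loop-longitudes are trivial in the $Q_i$. So its non repeated Milnor invariants vanish. If $S$ were link-homotopic to a trivial surface-link, the latter would have a coloring with $\theta\neq0$, contradicting Lemma \ref{lem:ktriv}.

Finally, all $\sigma_i$ vanish on $\theta(S)$ since $S$ is embedded. By Theorem \ref{thm:main}, this class is also realized by a link map of spheres, which is non trivial for the same reason.
\end{proof}

\subsection{One singular component}

\begin{theo}\label{thm:BT}
A link map $f$ of $\ell$ spheres whose last $\ell-1$ components are embedded is link-homotopically trivial.
\end{theo}

\begin{proof}
View $f$ in $S^4$, and color it by choosing arcs from a basepoint to the components. By Theorem \ref{thm:main}, it suffices to show that $\theta(f)=0$.

Write $Q=Q_1$ and $N=N_1$. Let $\Delta\subset\Z Q$ be the augmentation ideal, and let $I$ be the kernel of $\e\colon\Z Q\to N$. This is a two-sided ideal, because for each $g\in Q$ there is an endomorphism of $G$ fixing $Q$ and sending $x_1$ to $gx_1g^{-1}$. Choose $k\geq1$ such that $\Delta^k$ annihilates $N$ and $\Lambda^2N$. For $s\in1+\Delta^k$, right multiplication by $s$ on $\Z Q$ commutes with $\e$. It thus induces a self-map $r_s$ of $K$, which is the identity on $K_0=BG\cup E_2\cup\cdots\cup E_\ell$.

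\emph{Step 1. The map $r_s$ is injective on $\pi_4(K)$.} In \eqref{eq:ss}, it acts as the identity on $\mathsf E^2_{2,q}$ for $q\leq2$. It acts on $\mathsf E^2_{4,0}\subset\Z Q$ by $a\mapsto\overline sas$, which is injective since $\Z Q$ is a domain. So $r_s$ is the identity on $H_j(E_1,BG)$ for $j\leq3$, and it is injective for $j=4$. By the Atiyah--Hirzebruch spectral sequence, it is injective on $\pi_4^s(E_1,BG)=\pi_4^s(K,K_0)$. An element of $\pi_4^s(K)$ killed by $r_s$ therefore comes from $K_0$. It is then fixed by $r_s$, hence zero.

\emph{Step 2. Some $r_s$ kills $\theta(f)$.} Let $U$ be the exterior of the embedded components, and let $A$ be the union of $\p U$ with the arcs leading to it. By Alexander duality, $H_j(U,A;\Z)=0$ for $j\leq2$. Since $e_1=0$, we have $E_1\simeq\LL(I)$ over $BQ$. The meridians in $A$ have monodromy $x_2,\ldots,x_\ell\in Q$. So an adapted map can be chosen to restrict on $U$ to a section of $\LL(I)$ vanishing on $A$. Let $v\in H^2(U,A;I)$ be its class. Composing with $r_s$ replaces $v$ by $vs$.

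The zero section gives a map adapted to the embedded components alone. This map is null-homotopic by Lemma \ref{lem:ktriv}, applied after adding a small sphere of the first color. It remains to find $s$ with $vs=0$.

Let $C$ be the cellular chain complex of $(U,A)$ over $\Z Q$. Lifting a contraction of $\Z\otimes_{\Z Q}C$ in degrees at most two, we get a chain map $\varphi$, homotopic to the identity, with $\varphi(C_2)\subset\Delta C_2$. Precomposing with $\varphi^n$ shows that $v$ is represented by a cocycle with values in $\Delta^n$, for every $n$. Thus $v$ lies in $D\Delta^n$ for every $n$, where $D$ is the finitely generated right module
\[ D=\mathrm{Hom}_Q(C_2,\Z Q)\big/\delta\,\mathrm{Hom}_Q(C_1,I)\ \supset\ H^2(U,A;I). \]
The augmentation ideal of a finitely generated nilpotent group has the Artin--Rees property \cite[Ch.~11]{Passman}: for every submodule $D'\subset D$, there is an $n$ with $D'\cap D\Delta^n\subset D'\Delta^k$. Taking $D'=v\,\Z Q$, we get $v=va$ with $a\in\Delta^k$, and we set $s=1-a$.
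\end{proof}

\section{Proof of Theorem \ref{thm:cob}}\label{sec:proof}

All cycles in this section are admissible colored cycles in $B^4$. Adding small spheres, we assume that no color is empty. For $0\leq k\leq\ell$, say that $F$ is \emph{$k$--standard} if, for all $i\leq k$, the color $F_i$ is $\Sigma_i$, mapped to $Y_i$ by $q_i$. A \emph{$k$--cobordism} is a cobordism whose first $k$ colors are tracks of homotopies, with the maps $q_i$ constant in time. Let $\CC_k$ be the set of $k$--standard cycles up to $k$--cobordism. Theorem \ref{thm:cob} asserts that $\CC_\ell\to\CC_0$ is a bijection. We fix $k\geq1$, and construct an inverse for $\CC_k\to\CC_{k-1}$.

A \emph{$k$--move} is one of the following:
\begin{itemize}
\item a finger move, or the creation of a double point by a cusp homotopy, within any one color;
\item the birth of a small sphere, or the addition of a tube, within a color $i>k$.
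\end{itemize}
Each move takes place in a ball, which is a regular neighborhood of a point or an arc, called its \emph{core}. The cover is unchanged outside this ball. Inside the ball, it exists by Corollary \ref{cor:ext}, and it is determined by Lemma \ref{lem:ext} and \eqref{eq:H1}.

By general position, a $k$--cobordism decomposes into isotopies, homotopies of the maps $F_i\to Y_i$ for $i>k$, $k$--moves and their inverses; see \cite[Sec.~5]{BT} and \cite[Ch.~1]{FQ}. We may assume that no color is empty at any level. Indeed, for $i>k$, we can add a thin $3$--sphere along an arc running in the complement from near the bottom to near the top.

Let $F$ be $(k-1)$--standard, and set $Z=B^4\setminus\bigcup_{j\neq k}F_j$. In what follows, $2$--complexes in $Z$ meet $S^3$ only along $\p F_k$.

\begin{defi}
A \emph{carrier} for $F$ is a regular neighborhood $U\subset Z$ of a connected $2$--complex, such that $U$ is a neighborhood of $F_k$ and the $Q_k$--cover of $U$ is its universal cover.
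\end{defi}

\begin{lemme}\label{lem:carrier}
There are $k$--moves on the colors $j\neq k$, with disjoint cores avoiding any given $2$--complex in $Z$, after which every $2$--complex in $Z$ containing $F_k$ lies in a carrier.
\end{lemme}

\begin{proof}
The image of the monodromy contains a conjugate of each $m_j$, so it is all of $G$ by nilpotency. Hence the fibers of $\wh V_j\to Y_j$ are connected, where $V=B^4$. For $j>k$, we can therefore add tubes along arcs in $\wh V_j$ until $F_j$ is connected and $\pi_1(F_j)\to\pi_1(Y_j)$ is onto. For $j<k$ this already holds. By Lemma \ref{lem:group}, the reduced group of $Z$ is now $Q_k$.

Since $Q_k$ is finitely presented, it is the quotient of $\pi_1(Z)$ by finitely many commutators of two meridians of a same color. A finger move adds exactly one such relation, which can be prescribed \cite{Casson,FQ}. So we can achieve $\pi_1(Z)=Q_k$. All cores are arcs. We can slide their ends to the original surface, and make them disjoint from each other and from a given $2$--complex.

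Finally, given a $2$--complex containing $F_k$, add to it the $2$--skeleton of a compatible triangulation of a large compact part of the interior of $Z$. A regular neighborhood of the union is a carrier.
\end{proof}

\begin{lemme}\label{lem:lift}
Let $U$ be a carrier for $F$. There is a lift $\Sigma_k\to\wh U$ of $q_k$ which has the same boundary as $F_k$ and is homologous to it relative to the boundary. It is unique up to homotopy through such lifts.
\end{lemme}

\begin{proof}
The fiber $\wt U$ of $\wh U\to Y_k$ is simply connected. By obstruction theory, lifts of $q_k$ with the given boundary exist, and their homotopy classes form a torsor under
\[ H^2\big(\Sigma_k,\p\Sigma_k;\pi_2(\wt U)\big)\cong H_0\big(\Sigma_k;H_2(\wt U)\big)\cong H_0\big(Y_k;H_2(\wt U)\big). \]
The second isomorphism holds because $q_k$ is $\pi_1$--surjective. As $H_3(Y_k)=0$, the Serre spectral sequence identifies the last group with the kernel of $H_2(\wh U)\to H_2(Y_k)$. Under this identification, the difference of two lifts is the difference of their homology classes. Since $F$ is admissible, the difference between $F_k$ and any lift lies in this kernel, and the lemma follows.
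\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cob}]
Given a carrier $U$, replace $F_k$ by a generic lift as in Lemma \ref{lem:lift}. Homologous surfaces are bordant, so by Corollary \ref{cor:ext} we obtain a $k$--standard cycle which is $(k-1)$--cobordant to $F$ and has the same cover outside $U$. By \eqref{eq:H1}, the cover inside $U$ is uniquely determined. Homotopic lifts thus give $k$--cobordant cycles, and we get a well-defined class $s_U(F)\in\CC_k$. It has the following properties.
\begin{enumerate}
\item[(a)] If $U\subset U'$ are carriers, then $s_U(F)=s_{U'}(F)$. We can therefore shrink $U$ to a thin neighborhood of the $2$--skeleton of a triangulation of $U$ in which $F_k$ is a subcomplex. By general position, an isotopy fixing $F$ then moves $U$ off the cores, hence off the balls, of any given disjoint moves on the other colors. This does not change $s_U(F)$.
\item[(b)] If $a$ is a family of $k$--moves on the colors $j\neq k$, performed outside $U$, then $U$ is a carrier for the resulting cycle $aF$, and $s_U(aF)=s_U(F)$. Indeed, the two classes have representatives which differ by the moves $a$.
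\end{enumerate}

\emph{Step 1. The class $s_U(F)$ does not depend on $U$.} Given two carriers, use (a) to assume that they are thin neighborhoods of $2$--complexes containing $F_k$, in general position. By Lemma \ref{lem:carrier}, after moves avoiding these two complexes, both lie in a single carrier. We conclude with (a) and (b).

\emph{Step 2. Definition of the inverse.} For any $(k-1)$--standard $F$, Lemma \ref{lem:carrier} provides a family $a$ of disjoint $k$--moves on the colors $j\neq k$ such that $aF$ has a carrier $U$. Set $s(F)=s_U(aF)$. If $a'$ is another such family, we can make it disjoint from $a$ by an isotopy. By (a), (b) and Step 1, the classes obtained from $aF$ and from $a'F$ both equal the class obtained from $aa'F$. So $s(F)$ depends only on $F$.

\emph{Step 3. Invariance under $(k-1)$--cobordism.} Isotopies and homotopies of the maps $F_i\to Y_i$, for $i\geq k$, clearly preserve $s(F)$. Let $b$ be a $(k-1)$--move on $F$, and choose $a$ as in Lemma \ref{lem:carrier}, disjoint from $b$.

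If $b$ acts on a color $j\neq k$, then it is a $k$--move. By (a), there is a carrier $U$ for $aF$ which misses the ball of $b$. By (b), we get $s(bF)=s_U(abF)=s_U(aF)=s(F)$.

If $b$ acts on the $k$--th color, choose a carrier $U$ for $aF$ which contains the core of $b$, hence its ball after an isotopy. Then $U$ is also a carrier for $abF$. The cycles $aF$ and $abF$ agree outside $U$, and their $k$--th colors are homologous in $\wh U$. So again $s(bF)=s(F)$.

We have thus defined a map $s\colon\CC_{k-1}\to\CC_k$, and $s(F)$ is $(k-1)$--cobordant to $F$. If $F$ is already $k$--standard, we can take $F_k$ itself as the lift in Lemma \ref{lem:lift}. Then $s(F)$ is the class of $aF$, which is that of $F$. Hence $s$ is inverse to $\CC_k\to\CC_{k-1}$.
\end{proof}

\section{Homology of the reduced free group}\label{sec:algebra}

Let $\g_n$ be the quotient of the free Lie algebra over $\Q$ on $X_1,\ldots,X_n$ by all brackets with a repeated letter. It is the Malcev Lie algebra of $\RF_n$, so there is a natural isomorphism $H_*(\RF_n;\Q)\cong H_*(\g_n)$ \cite{Nomizu}. These groups are multigraded, and the endomorphism squaring $x_i$ doubles $X_i$. The algebra $\g_n$ is the sum of its multilinear parts $\mathrm{Lie}(S)$, over the non empty subsets $S$ of $\{1,\ldots,n\}$. Recall that $\mathrm{Lie}(S)$ has dimension $(|S|-1)!$, and is the regular representation of the group of permutations of $S$ fixing any given element.

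\begin{prop}\label{prop:H4}
The group $H_4(\g_5)$ is non zero in some multidegree $d\leq\omega=(2,2,2,2,2)$.
\end{prop}

\begin{proof}
Suppose not. In a minimal multigraded free resolution of $\Q$ over the enveloping algebra, the $j$--th module is generated by $H_j(\g_5)$, and each generator of the next module has non zero boundary. So $H_j(\g_5)$ vanishes in all multidegrees $d\leq\omega$, for every $j\geq4$.

The groups $H_0$, $H_1$ and $H_2$ also vanish in multidegree $\omega$. For $H_2$ this follows from Hopf's formula, since a Lie element of multidegree $\omega$ is a sum of brackets $[X_i,y]$ in which $y$ has a repeated letter.

Hence the character of $\mathfrak S_5$ on $H_3(\g_5)_\omega$ is $-\chi$, where $\chi$ is the equivariant Euler characteristic of $(\Lambda^*\g_5)_\omega$. Explicitly, $\chi(\tau)$ is the coefficient of $t^\omega$ in $\det(1-\tau t\,|\,\g_5)$, where $t$ multiplies $X_i$ by the variable $t_i$. We compute three values, working modulo the cubes of the variables. We write $t^S=\prod_{i\in S}t_i$, and $\Psi(t)=\sum_T|T|!\,t^T$, the sum being over all subsets of the variables under consideration.

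\emph{The identity.} Let $D_n=\prod_S(1-t^S)^{(|S|-1)!}$. Let $e(a,b)$ be the coefficient in $D_n$ of a monomial with $a$ exponents equal to $2$, $b$ exponents equal to $1$, and the others zero. We have
\[ D_{n+1}=D_n\Big(1-t_{n+1}\Psi(t)+\tfrac12t_{n+1}^2\big(\Psi(t)^2-\Psi(t^2)\big)\Big), \]
which gives the recursions
\begin{align*}
e(a,b+1)&=-\sum_{i,j}\binom ai\binom bj(i+j)!\ e(a-i,b-j+i),\\
e(a+1,0)&=\sum_{i+j\leq a}\frac{a!}{i!\,j!\,(a-i-j)!}\cdot\frac12\left(\frac{i!^2\,(2i+j+1)!}{(2i+1)!}-\delta_{j,0}\,i!\right)e(a-i-j,j).
\end{align*}
They yield the following values of $e(a,b)$:
\[
\begin{array}{c|rrrrr}
 &b=0&1&2&3&4\\\hline
a=0&1&-1&0&0&0\\
1&0&1&1&3&\\
2&-1&-1&-4&&\\
3&-1&-2&&&\\
4&-3&&&&
\end{array}
\]
Therefore
\[ \chi(1)=e(5,0)=-8-72+144-24+120-6+144-576+276=-2. \]

\emph{The transposition $(12)$.} The determinant is a product over the orbits of subsets $S$. Set $y=t_1t_2$, and let $T\subset\{3,4,5\}$. The subsets $T$ contribute $D_3$. The orbit of $\{1\}\cup T$ contributes $(1-yt^{2T})^{|T|!}$. The subset $\{1,2\}\cup T$ contributes $1+y$ if $T$ is empty, and $(1-y^2t^{2T})^{(|T|+1)!/2}$ otherwise. Using $\sum_T(|T|+1)!\,t^{2T}=\Psi(t^2)^2$, we find that the coefficient of $y^2$ in the product is $-D_3\,\Psi(t^2)$. Hence
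\[ \chi\big((12)\big)=-\big(e(3,0)+3e(2,0)+6e(1,0)+6e(0,0)\big)=-2. \]

\emph{The cycle $(123)$.} Set $y=t_1t_2t_3$. The subsets of $\{4,5\}$ contribute $D_2$. The orbits of $\{1\}$, $\{1,2\}$ and $\{1,2,3\}$ contribute $1-y$, $1-y^2$ and $1+y+y^2$, and all other orbits contribute $1$. The product is $D_2\,(1-y^2)$, so $\chi\big((123)\big)=-e(2,0)=1$.

Thus $H_3(\g_5)_\omega$ has dimension $2$, and transpositions act on it with trace $2$, hence trivially. The whole group $\mathfrak S_5$ then acts trivially. But a $3$--cycle has trace $-1$, which is a contradiction.
\end{proof}

\end{document}
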